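# Floer homology in orbifold divisor complements and symplectic instanton homology for all simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daemi and Fukaya developed Lagrangian Floer theory in smooth divisor complements, and proposed it as a route to the symplectic side of the Atiyah–Floer conjecture for groups other than SU(2). We construct a symplectic instanton homology for every compact simply connected simple Lie group of rank at least two and every closed oriented 3-manifold. We prove that it is a topological invariant and satisfies a Künneth formula. The main tool is a Floer theory over $\mathbb Z$ in the complement of a singular divisor in an orbifold. It requires a sign condition, uses no virtual techniques, and is independent of the compactification.

## 1. Introduction

A Heegaard splitting determines two Lagrangians in a moduli space of flat connections. The Atiyah–Floer conjecture concerns their Floer homology. For SU(2), Manolescu and Woodward [MW] defined such a group in the *extended* moduli space, which is smooth but open, by analyzing a degenerate compactification. Daemi and Fukaya [DF1, DF2, DF3] built a Floer theory in the complement of any smooth divisor, and suggested that it should lead to other Lie groups [DF0, Section 2]. In higher rank, however, the natural compactifications are orbifolds and their divisors have crossings. The purpose of this paper is to construct the invariant in every rank.

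Let $G$ be a compact simply connected simple Lie group of rank $r\ge2$, with dual Coxeter number $h$. The extended moduli space of a surface of genus $g$ is an open subset $N\subset G^{2g}$. A handlebody bounded by the surface determines a Lagrangian $G^g\subset N$ (see Section 6).

**Theorem 1.** *Let $Y$ be a closed connected oriented 3-manifold. The Lagrangians of any Heegaard splitting of $Y$ of genus at least $g_0(G)$ have a Floer homology $HSI_G(Y)$. It is a finitely generated, relatively $\mathbb Z/4h$-graded abelian group, whose isomorphism class depends only on $Y$ and $G$. Moreover:*

1. *$HSI_G(S^3)=\mathbb Z$. The Euler characteristic of $HSI_G(Y)$ is $\pm|H_1(Y)|^r$ if $b_1(Y)=0$, and is zero otherwise.*
2. *$HSI_G(Y\#Y')$ is the homology of the tensor product of the Floer complexes of $Y$ and $Y'$.*
3. *$HSI_G(-Y)$ is the homology of the dual of the Floer complex of $Y$.*

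The construction applies to any symplectic manifold $U=X\setminus D$ with a *negative compactification* (Definition 3.1). The main requirement is
$$c_1(X)=c[\omega]-\sum_j b_j[D_j],\qquad c>0,\quad b_j>0 .$$

**Theorem 2.** *Let $U$ have a negative compactification, and suppose that $c_1$ does not take the value $1$ on $\pi_2(U)$. Let $L_0,L_1\subset U$ be closed, simply connected, spin Lagrangians.*

1. *Counting holomorphic strips in $U$ defines a Floer homology $HF(L_0,L_1;U)$ over $\mathbb Z$. It is invariant under compactly supported Hamiltonian isotopies.*
2. *Let $U\subset U'$ be an open symplectic embedding, where $U'$ satisfies the same hypotheses with the same $c$. Then $HF(L_0,L_1;U)\cong HF(L_0,L_1;U')$. In particular, for given $c$ the group is independent of the compactification.*

The obstructed strata studied in [DF2] consist of curves with components inside the divisor. We never examine those components. When the $b_j$ are positive, the principal component of a degenerate curve already has too small an index to exist.

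Two observations bring Theorem 1 within this framework. First, when $r\ge2$ the extended moduli space has a symplectic cut large enough to make every $b_j$ positive. Second, the isotropy groups of the cut have bounded order, while their fixed loci have codimension growing with the genus. Stabilizing the splitting therefore makes the orbifold points harmless.

**Remark 1.1.** For SU($n$), Floer homologies have been defined by adding an auxiliary torus or link which removes the reducible connections [KM, WW1]. Bai [B] expressed the SU($n$) Casson invariants in the extended moduli space. To our knowledge, no Floer homology of arbitrary closed 3-manifolds was available for the other simple groups. The Künneth formula for SU(2) is due to Cazassus [C].

Our index argument descends from Oh [O]. The sign condition resembles the discrepancy conditions of McLean [M], and the orbifold index formula follows [CR, CP]. The cuts are those of Woodward [W] (see also [MT]). Our polytope is a small modification of the anticanonical polytope of the wonderful compactification. The triangularity argument in Section 7 is an idea of Lekili and Lipyanskiy [LL].

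**Remark 1.2.** Because of the sign condition, Theorem 2 does not contain the theorem of [DF1, DF2, DF3]. We do not construct the equivariant refinement of $HSI_G$, and we do not compare $HSI_G$ with gauge theory.

**Outline of Contents.** Section 2 explains the argument in a special case. Section 3 introduces the curves which appear as limits and computes their dimension. In Section 4 we state the main analytical result and deduce Theorem 2. That result is proved in Section 5. Section 6 compactifies the extended moduli space, and Section 7 proves Theorem 1.

## 2. A Special Case

Let $X$ be a closed symplectic manifold and $D$ a smooth divisor with $c_1(X)=c[\omega]-b[D]$. A strip in $X$ from $x$ to $y$, with symplectic area $E(u)$, satisfies
$$\operatorname{ind}u=2cE(u)+\kappa(x,y)-2b\,(u\cdot D).$$
Suppose that strips $u_k$ in $X\setminus D$ converge to $v$ away from finitely many points. Then $E(v)\le E(u_k)$ and $v\cdot D\ge0$. If $b>0$, either no energy is lost and $v$ misses $D$, or the index drops. For reasons of parity it drops by at least two. Spheres in $D$ may have negative Chern number, but they do not enter this comparison.

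For SU(2), every symplectic cut of the extended moduli space has $b<0$, and $b$ tends to $0$ at the degenerate cut used in [MW]. This is why we assume $r\ge2$.

## 3. Fredholm Theory of Generalized Curves

### 3.1. Compactifications and Boundary Conditions

The *age* of a unitary map with eigenvalues $e^{2\pi i a_k}$, $a_k\in[0,1)$, is $\sum a_k$. An ordered pair of Lagrangian subspaces can be written as $\operatorname{span}_{\mathbb R}(e_k)$ and $\operatorname{span}_{\mathbb R}(e^{\pi i a_k}e_k)$, for a unitary basis and $a_k\in[0,1)$. Its *total angle* is $\sum a_k$.

**Definition 3.1.** Let $(X,\omega)$ be a closed effective symplectic orbifold. Let $s_j$ be sections of finitely many Hermitian orbifold line bundles $\mathcal L_j$ with connections. Write $D$ for the union of their zero sets and $U=X\setminus D$. These data form a *negative compactification* of $U$ if the following hold.

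- **(N1)** Some compatible almost complex structure $J^0$ satisfies
$$|\bar\partial s_j|\le C|s_j|\quad\text{for all }j. \tag{3.1}$$
- **(N2)** $U$ contains no orbifold point, and every nontrivial element of an isotropy group has age at least $1$.
- **(N3)** $c_1(X)=c[\omega]-\sum b_jc_1(\mathcal L_j)$ in $H^2(X;\mathbb R)$, with $c>0$ and all $b_j>0$.
- **(N4)** $H_1(U;\mathbb R)\to H_1(X;\mathbb R)$ is injective.

We fix a common multiple $m$ of the orders of the isotropy groups. Almost complex structures on $X$ are always compatible and satisfy (3.1) uniformly. They may depend on the point of the domain.

**Definition 3.2.** A *boundary condition* is a compact set $\Lambda\subset X$ in which $\Lambda\cap U$ is a dense oriented spin Lagrangian submanifold. In a small chart $(V,\Gamma)$ centered at any point of $\Lambda$ we require the following.

- **(B1)** The preimage of $\Lambda$ is a union of Lagrangian submanifolds, called *branches*, which $\Gamma$ permutes transitively. They meet cleanly, they are disjoint over $U$, and the orientation extends to each.
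- **(B2)** Two distinct branches have total angle at least $2$ at the center.
- **(B3)** $\mathcal L_j^m$ has an invariant trivialization in which $s_j^m$ is real and nonnegative on all branches.

We consider two problems. The first concerns strips with boundary on transverse Lagrangians $L_0,L_1\subset U$ as in Theorem 2. The second concerns polygons with a fixed domain and boundary conditions $\Lambda_0,\dots,\Lambda_n$. Here $\Lambda_0,\Lambda_n\subset U$ are simply connected and transverse. Every other pair of consecutive boundary conditions meets cleanly in a compact connected submanifold of $U$. We assume that
$$H^1(X;\mathbb R)\to\bigoplus_iH^1(\Lambda_i;\mathbb R)\quad\text{is surjective.} \tag{3.2}$$
For strips this is automatic.

### 3.2. Generalized Curves

Let $S$ be the domain of either problem. A *generalized curve* consists of a finite set $Z\subset S$ of *punctures* and a finite energy holomorphic map $u:S\setminus Z\to U$ satisfying the boundary conditions. We require that $u$ extends over no puncture as a map to $U$. The next lemma is proved in Section 5.

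**Lemma 3.3.** *At a puncture $p$, the map $u$ has a limit in $D$. Take a chart centered at this limit and a local coordinate $z$ at $p$.*

1. *If $p$ is interior, then $w\mapsto u(w^m)$ lifts to a smooth map of a disc.*
2. *If $p$ is on the boundary, then $u$ lifts with boundary on two branches, and converges exponentially in strip-like coordinates. If the branches coincide, the lift extends smoothly.*
3. *In both cases $s_j^m\circ u=e^{\sigma}z^{k_j}$, with $\sigma$ continuous and $k_j\ge0$. Some $k_j$ is positive.*

An interior puncture is *twisted* if the monodromy $\gamma$ of the lift is nontrivial, and we then put $\tau_p=2\operatorname{age}(\gamma)$. A boundary puncture is *twisted* if its two branches differ, and $\tau_p$ is then their total angle. In both cases $\tau_p\ge2$. Let $n_j(u)$ be the sum of $k_j/m$ over interior punctures and of $k_j/2m$ over boundary punctures.

We linearize the equation in Sobolev spaces with a small exponential weight at the twisted punctures and the clean corners. The limit is allowed to move in the fixed locus or the clean intersection. The resulting operator is Fredholm [S]. Define $\dim u$ as its index, plus $2$ for each twisted interior puncture and $1$ for each twisted boundary puncture.

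**Lemma 3.4.** *We have*
$$\dim u=2cE(u)+\kappa-2\sum_jb_jn_j(u)-\sum_{\substack{p\ \rm twisted\\ \rm interior}}(\tau_p-2)-\sum_{\substack{p\ \rm twisted\\ \rm boundary}}(\tau_p-1). \tag{3.3}$$
*The constant $\kappa$ depends only on the limits at the transverse ends, and is additive under concatenation.*

*Proof.* The bundles $(\det TX)^m$ and $\mathcal L_j^m$ descend to the underlying space of $X$. By (B1) and (B3) they are trivialized, up to positive scalars, over each $\Lambda_i$. Multiplying their relative Chern classes by $2/m$ and $1/m$ gives classes $\mu$ and $d_j$ in $H^2(X,\sqcup\Lambda_i;\mathbb R)$. This group injects into $H^2(X;\mathbb R)$ by (3.2). Hence (N3) gives
$$\mu=2c[\omega]-2\sum b_jd_j .$$

At a twisted puncture, the bounded solutions of the limiting linear equation are generated by sections $z^{a_k}e_k$, where the $a_k$ define the age or the total angle. This frame extends the pulled-back bundle pair over the puncture. The operator has the index of the extended pair. The determinant of the frame vanishes to order $\sum a_k$, so the extension lowers the Maslov number by $\tau_p$.

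Let $u,u'$ have the same limits at the transverse ends. Join their other corners by paths in the clean intersections. This gives a class $u-u'\in H_2(X,\sqcup\Lambda_i)$. By the Riemann–Roch theorem their indices differ by
$$\mu(u-u')-\sum\tau_p(u)+\sum\tau_p(u').$$
Also $d_j(u-u')=n_j(u)-n_j(u')$. Thus the number $\kappa$ defined by (3.3) is the same for $u$ and $u'$. The argument is topological, so it applies to concatenations. All the other terms in (3.3) are additive. ∎

A *broken generalized curve* is a chain of generalized strips with matching ends. In the second problem the chain is attached to a generalized polygon. Its energy and dimension are the sums over its pieces.

**Corollary 3.5.** *Let $u$ be a curve in $U$ of index $i$. Let $v$ be a broken generalized curve with the same transverse ends and $E(v)\le E(u)$. Then either $v$ has no punctures and $E(v)=E(u)$, or $\dim v\le i-2$.*

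*Proof.* Suppose the first alternative fails. Then $i-\dim v$ is a positive integer by (3.3). If there is a twisted boundary puncture, this integer is greater than $\tau_p-1\ge1$. Otherwise the extended boundary conditions are oriented. The parity of the index is then determined by the ends, so $i-\dim v$ is even. ∎

**Lemma 3.6.** *After a generic perturbation of $J$ supported in a compact subset of $U$, all nonconstant generalized curves are cut out transversely. Hence $\dim u\ge1$ for nonconstant strips and $\dim u\ge0$ for nonconstant polygons.*

*Proof.* There are countably many types of twisted punctures, and we apply the Sard–Smale theorem to each. An element of the cokernel vanishes if it vanishes on an open set.

For a polygon, perturb $J$ near a boundary arc mapped to $\Lambda_0$. For a strip, perturb $J_t$ near $L_0\cap L_1$ and use regular points near an end [FHS, Theorems 4.3 and 5.1]. The proof that regular points are dense applies on horizontal lines missing the punctures, since unique continuation holds on the connected set $S\setminus Z$. Finally, translation acts freely on nonconstant strips. ∎

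## 4. The Main Analytical Result and Floer Homology

**Proposition 4.1.** *Let $u_k$ be holomorphic curves in $U$ with the same energy $E$ and the same transverse ends. A subsequence converges, after translations and away from finitely many points, to a broken generalized curve $v$ with these ends and $E(v)\le E$. If $v$ has no punctures and $E(v)=E$, this is Floer convergence inside a compact subset of $U$.*

The second part of the result allows an arbitrary geometry near $D$. Let $s=\bigotimes s_j$. Choose the metric and connection so that $|s|\le1$, and so that $s$ is parallel of length one near $L_0\cup L_1$. Put $\ell=\log|s|$ and $K_k=\{\ell\ge-k\}$.

**Proposition 4.2.** *Let $U\subset U'$ be an open symplectic embedding. Let $J_k$ be compatible families on $U'$ which converge to $J$ in $C^\infty_{loc}(U)$ and satisfy $|J_k-J|\le e^{-k}$ on $K_k$. Let $u_k$ be $J_k$-holomorphic strips in $U'$ from $x$ to $y$, of energy $E$.*

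*Then there is a broken generalized $J$-strip $v$ in $X$ from $x$ to $y$ with $E(v)\le E$. If $v$ has no punctures and $E(v)=E$, a subsequence of $u_k$ Floer converges to $v$ inside a compact subset of $U$.*

*Proof of Theorem 2.* (1) Make $L_0$ and $L_1$ transverse. Choose $J$ as in Lemma 3.6, equal to $J^0$ outside a compact subset of $U$. Since the Lagrangians are simply connected, a strip in $U$ from $x$ to itself has index in $2c_1(\pi_2(U))$. So strips of index $1$ or $2$ have distinct ends.

A limit $v$ of such strips has a nonconstant piece, and hence $\dim v\ge1$. This excludes the second alternative of Corollary 3.5. The strips of index at most $2$ therefore stay in a compact subset of $U$ and degenerate only by breaking. The usual gluing and orientation theory [O, WW2] gives a complex $CF(L_0,L_1)$.

The same arguments apply to continuation maps and their homotopies, with Hamiltonian terms compactly supported in $U$. Here $E$ is the topological energy. It differs from the geometric energy by the integral of a bounded function over a compact part of the domain, and this integral passes to the limit. The moduli spaces have dimension at most one, so a drop by two is again impossible. This proves invariance under Hamiltonian isotopies and under compactly supported changes of $J$.

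(2) We may compute $HF(L_0,L_1;U')$ with any generic $J_k$ that is standard outside a compact subset of $U'$. Choose such $J_k$ as in Proposition 4.2. Let $u_k$ be $J_k$-strips of index one from $x$ to $y$, and let $v$ be given by that proposition.

The constants $\kappa(x,y)$ for $U$ and $U'$ agree. Indeed, the boundary loop of $v$ bounds in $X$. By (N4) it bounds a real 2-chain in $U$, and both constants can be evaluated on this chain.

Since $x\ne y$, we have $\dim v\ge1$. By (3.3), $v$ is a single strip of index one in $U$, and no energy is lost. Thus a subsequence of $u_k$ converges to $v$. Conversely, each of the finitely many $J$-strips of index one persists uniquely, with its sign. The two complexes are therefore equal for large $k$. ∎

## 5. Proof of the Main Analytical Result

### 5.1. Concentration of Energy

Over $U$, a chart $V\to V/\Gamma$ is a covering map. Hence a small disc or half-disc in $U$ lifts to $V$. By (B1) its boundary arc lifts to a single branch.

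Suppose the gradients of a sequence of curves in $U$, measured in the metric of $X$, blow up at a point. Rescaling by Hofer's lemma [MS, Section 4.6] gives maps with gradient $1$ at the center and at most $2$ nearby. They lift on a ball of fixed radius, where elliptic estimates bound their second derivatives. So energy at least some fixed $\hbar>0$ concentrates at the point. It also follows that sufficiently small energy on a domain forces a small gradient on a smaller domain.

### 5.2. Removal of Singularities

**Lemma 5.1.** *Let $Z$ be a relatively closed subset of a disc $B$, of logarithmic capacity zero. A finite energy holomorphic map $u:B\setminus Z\to U$ extends continuously to a map $B\to X$. The extension meets $D$ in a discrete set and is smooth elsewhere.*

*Proof.* There are cutoff functions which vanish near $Z$, tend to $1$ almost everywhere, and have gradients tending to zero in $L^2_{loc}$. Since $du\in L^2$, Stokes' theorem holds for pullbacks of smooth forms as if $Z$ were absent.

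This suffices for Lelong's proof of monotonicity. Work in a chart, on the finite cover of the domain to which $u$ lifts. If $J$ depends on the domain, use the graph of $u$. Choose linear coordinates centered at a point of the image, in which $J$ is standard at the origin. Let $A(\varrho)$ be the area in the ball of radius $\varrho$. Stokes' theorem for the radial Liouville form gives
$$(1-C\varrho)A(\varrho)\le\tfrac12\varrho A'(\varrho).$$
Hence $A(\varrho)\ge\varrho^2/C$ as long as the ball misses the image of the boundary.

Almost every circle about a given point misses $Z$. By the Courant–Lebesgue lemma, arbitrarily small such circles have short image. The area bound then confines the enclosed discs, so $u$ extends continuously.

In a linear Darboux chart, a circle with image of length $l$ lifts to a path from some $y$ to $\gamma y$. Since $\gamma^m=1$, the point $y$ lies within $Cl$ of a fixed vector $y_0$ of $\gamma$. Recentering the Liouville form at $y_0$ does not change its integral along the path, because $\omega(y_0,\gamma y-y)=0$. So the enclosed energy is at most $Cl^2$. Integrating the resulting differential inequality gives
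$$\int_{B_\varrho(p)}|du|^2\le C\varrho^{\delta} \tag{5.1}$$
for some $\delta>0$, locally uniformly in $p$.

In an invariant trivialization, $\zeta=s_j^m\circ u$ is continuous and $|\bar\partial\zeta|\le C|du||\zeta|$. By (5.1), the local Cauchy transform $\sigma$ of $\bar\partial\zeta/\zeta$ is continuous. The function $e^{-\sigma}\zeta$ is continuous and holomorphic off $Z$. It is therefore holomorphic, and its zeros are discrete. Away from these zeros, $u$ is a Hölder continuous $W^{1,2}$ solution with values in a manifold, so it is smooth. ∎

*Proof of Lemma 3.3.* At an interior puncture, Lemma 5.1 confines $u$ to a chart. Part (1) is then the usual removal of singularities. Part (3) was obtained in the last proof.

At a boundary puncture, use strip-like coordinates. The gradient tends to zero by Section 5.1. Take a chart centered at a limit point of $u$. While $u$ stays in this chart, it lifts to a strip with boundary on two cleanly intersecting branches. For such strips, of any length, small energy implies small diameter, and half-infinite strips converge exponentially [S]. So $u$ never leaves the chart, and (2) follows.

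Exponential convergence gives $du\in L^q$ for some $q>2$ in the coordinate $z$. By (B3), $s_j^m\circ u$ is real on the boundary. Reflection and the similarity principle give (3).

In either case the limit lies in $D$, since otherwise the puncture would be removable. ∎

### 5.3. Proof of Proposition 4.1

By Section 5.1, a subsequence converges in local lifts away from finitely many points. Each $s_j^m$ of the limit obeys the similarity principle. It is not identically zero, because one boundary condition lies in $U$. An isolated zero would have positive winding number, after reflection if it lies on the boundary. This is impossible for a uniform limit of nowhere vanishing functions. So the limit is a generalized curve.

Along the strip, or along the transverse end, apply the same argument to the finitely many sequences of translates which carry a definite amount of energy. Between them the gradient is small. The arcs across the strip are then short, so they stay near a single intersection point. Hence consecutive pieces have matching ends.

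Fatou's lemma gives $E(v)\le E$. If equality holds, no energy concentrates at a point or escapes into a clean corner, and the convergence is the usual one. ∎

### 5.4. Proof of Proposition 4.2

**Step 1 (A Dirichlet bound).** Write $\nabla s/s=d\ell+i\vartheta$. The form $d\vartheta$ is bounded on $X$. By (3.1), on $u_k^{-1}(K_k)$ we have
$$u_k^*\vartheta=*d(\ell\circ u_k)+O(|du_k|),$$
uniformly in $k$. Let $\chi(\ell)=\int_{-k}^{\ell}(1-a)^{-2}\,da$, and extend $\chi(\ell)\vartheta$ by zero from $K_k$ to $U'$. This form vanishes near the Lagrangians, so its differential integrates to zero over $u_k$.

Put $\phi_k=\log(1-\ell\circ u_k)$ on $u_k^{-1}(K_k)$, and $\phi_k=\log(1+k)$ elsewhere. Since $\chi$ and $\chi'$ are at most $1$, we obtain
$$\int|d\phi_k|^2=\int\chi'\,|d(\ell\circ u_k)|^2\le CE .$$
The functions $\phi_k$ vanish on the boundary. After passing to a subsequence, they converge weakly in $W^{1,2}$ to a function $\phi$. We may also assume that the measures $u_k^*\omega+|d\phi_k|^2$ converge to a finite measure $\nu$.

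**Step 2 (Convergence off a set of capacity zero).** Call a point *good* if, for large $k$, the maps $u_k$ send a fixed neighborhood of it into a fixed compact subset of $U$.

Let $p$ be an interior point with $\nu(\{p\})=0$, at which the averages of $\phi$ over small discs are bounded. For small $\varrho$ and large $k$, Chebyshev's inequality gives a circle about $p$, of radius in $[\varrho/2,\varrho]$, with two properties:

- the average of $\phi_k$ on it is bounded independently of $\varrho$;
- the angular energies of $\phi_k$ and $u_k$ on it are at most $C\nu(\overline{B_\varrho(p)})+o(1)$.

Its image is thus a short loop in a compact subset of $U$ independent of $\varrho$. For small $\varrho$, the ordinary monotonicity lemma near this compact set confines the enclosed disc. So $p$ is good.

A $W^{1,2}$ function has Lebesgue points outside a set of capacity zero [AH, Theorem 6.2.1]. The measure $\nu$ has countably many atoms. Hence the interior points which are not good form a relatively closed set of capacity zero.

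Small half-annuli about a boundary point have small $\nu$-measure. They contain cross-cuts with short image starting on a Lagrangian, and monotonicity confines the region between two such cross-cuts. So every boundary point has a punctured neighborhood of good points. The same argument confines rectangles of small energy near $L_0\cap L_1$.

**Step 3 (The limit).** On the good set, the usual bubbling analysis gives convergence away from a discrete subset. By Lemma 5.1 and the last paragraph of Step 2, the limit extends to a generalized strip. Applying this to translates, as in Section 5.3, produces $v$. Fatou's lemma gives $E(v)\le E$.

Suppose $v$ has no punctures and $E(v)=E$. Around any point there are small circles or semicircles on which $u_k$ converges to $v$. They enclose little energy, since none is lost. By monotonicity every point is good, and no bubbling occurs. ∎

## 6. Compactification of the Extended Moduli Space

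### 6.1. The Extended Moduli Space

Let $T\subset G$ be a maximal torus with positive chamber $\mathfrak t_+$. We normalize the inner product so that long roots have square length $2$, and the exponential map so that its kernel on $\mathfrak t$ is the coroot lattice. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\theta$ the highest root, and $\rho$ half the sum of the positive roots. Then $\langle\rho,\theta\rangle=h-1$. We write $\eta_+\in\mathfrak t_+$ for the conjugate of $\eta\in\mathfrak g$.

Let $\Sigma'$ be a closed oriented surface of genus $g$ with a disc removed. The boundary holonomy is the map
$$\Phi=\prod[A_i,B_i]:\operatorname{Hom}(\pi_1\Sigma',G)=G^{2g}\to G .$$
The exponential map embeds $\{\eta:\langle\theta,\eta_+\rangle<1\}$ in $G$. Let $N$ be the preimage of its image under $\Phi$, and define $\xi:N\to\mathfrak g$ by $\Phi=\exp\xi$. We use the following known facts.

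- **(E1)** $N$ has a symplectic form $\omega$ for which conjugation is Hamiltonian with moment map $\xi$. It is natural under orientation-preserving diffeomorphisms respecting the boundary [J, H, AMM]. We choose signs so that $\pi|z|^2$ on $\mathbb C$ generates counterclockwise rotation of period one.
- **(E2)** We have $\omega=\Omega-\xi^*\varpi$, where $\varpi$ is a fixed 2-form on $\mathfrak g$ vanishing at $0$. The quasi-Hamiltonian form $\Omega$ vanishes on $\{B_1=\dots=B_g=1\}$ and is invariant under central translations. On $G^{2g}\times G^{2g'}$ it is $\Omega+\Omega'\pm\frac12\langle\Phi^{-1}d\Phi\wedge d\Phi'\,\Phi'^{-1}\rangle$ [AMM, Sections 3, 6, 9].
- **(E3)** The class $[\omega]$ is integral and $c_1(N)=2h[\omega]$ [MeW].

By (E1) and (E2), a handlebody $H$ gives a $G$-invariant Lagrangian
$$L(H)=\operatorname{Hom}(\pi_1H,G)\cong G^g$$
contained in $\Phi^{-1}(1)$.

For $g\ge2$ the manifold $N$ is simply connected. Indeed, the subset removed from $G$ has codimension at least three. The critical points of $\Phi$ are the tuples centralized by a circle, which have codimension at least $4g-2$. So (E3) gives a relative $\mathbb Z/4h$-grading on the intersection points of two simply connected Lagrangians.

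### 6.2. The Polytope

Let $\beta_1,\dots,\beta_r$ be the basis dual to the simple roots, and put $\beta_0=\theta$. For small positive numbers $\varepsilon_0,\dots,\varepsilon_r$, define
$$\lambda=\frac{2\rho+\sum\alpha_i}{2h}+\sum_{i\ge1}\varepsilon_i\alpha_i,\qquad t_i=\langle\beta_i,\lambda\rangle\ \ (i\ge1),\qquad t_0=1-\varepsilon_0,$$
$$P=\{\eta\in\mathfrak t_+:\langle\beta_j,\eta\rangle\le t_j\ \text{ for }0\le j\le r\}.$$
An index $j$ is *active* at $\eta\in P$ if its inequality is an equality.

**Lemma 6.1.**

1. *If $j$ is active at $\eta$ and $\langle\alpha_i,\beta_j\rangle\ne0$, then $\langle\alpha_i,\eta\rangle>0$.*
2. *The $\beta_j$ which are active at a point are part of a basis of the coweight lattice.*
3. *The numbers $b_j=2ht_j-\langle2\rho,\beta_j\rangle-1$ are positive.*

*Proof.* We have $\sum_{k\ne i}\langle\alpha_k,\alpha_i^\vee\rangle\ge-3$ in every Dynkin diagram. Hence $\langle2\rho+\sum\alpha_k,\alpha_i^\vee\rangle\ge1$, and $\lambda$ is strictly dominant.

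For $\eta\in P$ write $\lambda-\eta=\sum q_k\alpha_k$, where $q_k=t_k-\langle\beta_k,\eta\rangle\ge0$. Then
$$\langle\alpha_i,\eta\rangle\ge\langle\alpha_i,\lambda\rangle-q_i|\alpha_i|^2. \tag{6.1}$$
This proves (1) for $j\ge1$.

If $G$ is not of type A, then $\theta=\beta_k$ for some $k\ge1$, and $t_k=1-\frac1{2h}+\varepsilon_k<t_0$. So $0$ is never active, and (1) and (2) hold.

In type $A_r$ with $r\ge2$, we have $\theta=\beta_1+\beta_r$ and $t_1+t_r=1+\varepsilon_1+\varepsilon_r$. Where $0$ is active, $q_1+q_r=\varepsilon_0+\varepsilon_1+\varepsilon_r$. This number is small, so (6.1) gives (1). It is also positive, so $0$, $1$ and $r$ are not all active. This gives (2).

Finally, $b_i=2h\varepsilon_i$ for $i\ge1$, and $b_0=1-2h\varepsilon_0$. ∎

### 6.3. The Cut

Put $f_j=\langle\beta_j,\xi_+\rangle$. Let $\xi(x)\in P$ have active set $I$, and let $\mathfrak g_I$ be the centralizer of $\{\beta_j\}_{j\in I}$. By Lemma 6.1(1), $\mathfrak g_I$ contains the centralizer of $\xi(x)$.

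By the cross-section theorem [W], $Q=\xi^{-1}(\mathfrak g_I)$ is symplectic near $x$, and
$$T_xN=T_xQ\oplus(\mathfrak g_I^\perp\cdot x). \tag{6.2}$$
The functions $f_j$, $j\in I$, are smooth near $G\cdot x$. They generate an action of $T_I=\mathbb R^I/\mathbb Z^I$ which commutes with $G$. On $Q$, the flow of $f_j$ is the action of $\exp(t\beta_j)$.

By Sard's theorem, we can choose the $\varepsilon_j$ so that $(t_j)_{j\in I}$ is a regular value of $(f_j)_{j\in I}$, for all $I$ and all $g$. The symplectic quotients
$$\{(y,z)\in N\times\mathbb C^I: f_j(y)+\pi|z_j|^2=t_j,\ j\in I\}/T_I \tag{6.3}$$
then glue to a closed symplectic orbifold $X$ [W]. The coordinate $z_j$ defines a section $s_j$ of a line bundle, vanishing transversely on a divisor $D_j$. The complement of these divisors is
$$U=\{x\in N: f_j(x)<t_j\text{ for all }j\}.$$

**Proposition 6.2.** *There is $g_0=g_0(G)$ such that, for $g\ge g_0$, $X$ is a negative compactification of $U$. The constants are $c=2h$ and the $b_j$ of Lemma 6.1.*

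*Proof.* **(N1).** Consider metrics such that, along each $D_j$, the plane $(TD_j)^\omega$ is orthogonal to $TD_j$ and $\nabla s_j$ is conformal on that plane. This condition is convex. Locally it is satisfied by any metric invariant under the torus rotating the $z_j$. So such a metric exists globally.

For the compatible $J^0$ obtained by polar decomposition, $\nabla s_j$ is complex linear along $D_j$. Thus $\bar\partial s_j$ vanishes on $D_j$, which gives (3.1).

**(N2).** By Lemma 6.1(2), $T_I$ embeds in $T/Z(G)$. The isotropy group at $[x,0]$ is its intersection with the stabilizer of $x$. Stabilizers in $T$ of points of $G^{2g}$ are intersections of the finitely many stabilizers of points of $G$. So only finitely many isotropy groups occur, independently of $g$ and the $\varepsilon_j$. Let $m$ be a common multiple of their orders.

Let $\gamma\ne1$ be an isotropy element. Under conjugation, its fixed space in $T_xN\cong\mathfrak g^{2g}$ has codimension at least $4g$. Conjugation agrees with the $T_I$-action on $T_xQ$, which has codimension at most $\dim G$. The reduction (6.3) removes only trivial summands. So $\gamma$ has at least $2g-\frac12\dim G$ eigenvalues different from $1$. Each contributes at least $1/m$ to the age. We may take $g_0=m+\dim G$.

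**(N3) and (N4).** Fix a component of $D_j$. Its generic point is a manifold point, by (N2). Take $x\in U$ close to such a point, with $\xi(x)\in\mathfrak t_+$. Choose $n>0$ with $n\beta_j$ in the coroot lattice.

The loop $\exp(tn\beta_j)$ bounds a disc in $G$. Applying this disc to $x$ gives a disc $v\subset U$, which bounds the $n$-fold orbit of $f_j$. This orbit is a multiple of a meridian. Since meridians span the kernel of $H_1(U;\mathbb R)\to H_1(X;\mathbb R)$, (N4) follows.

Close $v$ up with the $n$-fold normal disc $w$, obtaining a sphere $A$. It meets no other component of $D$, and $A\cdot D_j=n$. The moment map identity gives $\omega(v)=nf_j(x)$, while $\omega(w)=n(t_j-f_j(x))$. So $\omega(A)=nt_j$.

To compute $c_1(A)$, frame $TX$ along the orbit by the flow of $f_j$. This framing has degree $-n$ relative to a trivialization over $w$. Over $v$ we trivialize by the action of $G$. In the splitting (6.2), the two framings differ by $\mathrm{id}\oplus\operatorname{Ad}\exp(-tn\beta_j)$.

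The function $\langle\beta_j,\cdot\rangle$ is maximal at $\xi(x)$ on the adjoint orbit. So the weights of $\beta_j$ on the second summand are the numbers $-\langle\alpha,\beta_j\rangle$, for positive roots $\alpha$. The framing therefore has degree $n\langle2\rho,\beta_j\rangle$ over $v$. Hence $c_1(A)=n(\langle2\rho,\beta_j\rangle+1)$, and
$$(c_1-2h[\omega])(A)=-b_j\,(A\cdot D_j).$$

By (E3), $c_1(X)-2h[\omega]$ vanishes on $U$. It is therefore a linear combination of the components of the $D_j$, and the last formula identifies the coefficients. ∎

Theorem 2 now assigns a group $HF(L(H_0),L(H_1);U)$ to every Heegaard splitting of genus at least $g_0$. It is independent of the $\varepsilon_j$ by Theorem 2(2), because any two of the sets $U$ contain a third. By (E1), it depends only on the oriented diffeomorphism type of the splitting.

## 7. Construction of the Invariant

**Proposition 7.1.** *Take two Heegaard splittings of genus at least $g_0$. For suitable perturbations, the complex $CF''$ of their connected sum is isomorphic to the tensor product $CF\otimes CF'$ of their complexes.*

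We mark the objects of the second splitting with one prime, and those of the connected sum with two. The same $\varepsilon_j$ are used throughout. For $x\in G^{2g}$ and $x'\in G^{2g'}$, let $xx'$ be their concatenation.

### 7.1. The Boundary Conditions

Perturb $L_0$ and $L_1'$ slightly, so that both pairs of Lagrangians are transverse. Leave $L_1$ and $L_0'$ unchanged. By (E2), the forms $\omega''$ and $\omega$ agree on $N\times L_0'$, and so do the moment maps. The same holds for $\omega''$ and $\omega'$ on $L_1\times N'$.

Hence the submanifolds $L_i''=L_i\times L_i'\subset U''$ are transverse Lagrangians. They are Hamiltonian isotopic to the Lagrangians of the connected sum.

Let $M=X^-\times X'^-\times X''$, where a minus sign reverses the symplectic form. With the sections $\bar s_j\otimes\bar s_j'\otimes s_j''$, it is a negative compactification. We use four boundary conditions, taking closures in $M$:
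$$\begin{aligned}
\Lambda_0&=L_0\times L_0'\times L_0'', &
\Lambda_1&=\overline{\{(x,y',xx'):x\in U,\ x',y'\in L_0'\}},\\
\Lambda_3&=L_1\times L_1'\times L_1'', &
\Lambda_2&=\overline{\{(y,x',xx'):x'\in U',\ x,y\in L_1\}}.
\end{aligned}$$
The pair $\Lambda_0,\Lambda_3$ is transverse. The other consecutive intersections are
$$\Lambda_0\cap\Lambda_1\cong L_0\times L_0'\times L_0',\qquad \Lambda_1\cap\Lambda_2\cong L_1\times L_0',\qquad \Lambda_2\cap\Lambda_3\cong L_1\times L_1\times L_1' .$$
They are clean, simply connected and disjoint from the divisor.

**Lemma 7.2.** *The $\Lambda_i$ are boundary conditions and satisfy (3.2).*

*Proof.* By symmetry we treat $\Lambda_1$. Its open part is an open subset of a power of $G$, so it is spin.

The projection $N\times L_0'\to N$ preserves the $f_j$ and is equivariant for the tori $T_I$. Choose a slice $V$ for the quotient (6.3). Pull back its defining equations and extend them invariantly, to obtain a slice $V''$. In these charts, one branch is the product of $L_0'$ with the graph of a submersion. This submersion maps a coisotropic submanifold of $V''$ onto $V$ and preserves the coordinates $z_j$.

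The other branches are its translates by the elements $\gamma$ of the isotropy group of $V$. A translate meets the first branch cleanly, over the fixed locus $V^\gamma$. The orientation extends because the tori are connected. This proves (B1). On every branch $(\bar z_jz_j'')^m=|z_j|^{2m}$, while $s_j'$ does not vanish. This proves (B3).

For (B2), let $a_k$ be the angles between a branch and its translate. The number of nonzero $a_k$ and the product $\prod e^{2\pi ia_k}=(\det\gamma)^2$ are unchanged when we deform the $\gamma$-invariant complex structure. So $\sum a_k$ is unchanged.

We may therefore assume that $TV''$ is a unitary direct sum $TV\oplus W$. The branch is then tangent to the diagonal of $TV^-\oplus TV$, plus a summand on which $\gamma$ acts trivially. Unfolding the diagonal turns the boundary puncture into an interior one. So the total angle is $2\operatorname{age}(\gamma^{\pm1})\ge2$.

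Finally, the fibers of $\Lambda_1\to X$ are finite quotients of a power of $G$. Hence $H^1(\Lambda_1;\mathbb R)=H^1(X;\mathbb R)$. These classes vanish on $\Lambda_2$, whose projection to $X$ is $L_1$. The symmetric statement holds for $X'$, and (3.2) follows. ∎

### 7.2. Proof of Proposition 7.1

We count quadrilaterals in $U^-\times U'^-\times U''$ with these boundary conditions. On the transverse end, taken as outgoing, we use the product of the three regular almost complex structures.

**Constant solutions.** There is one constant quadrilateral at each point $(x,x',xx')$, where $x$ and $x'$ are generators. By Stokes' theorem, an element of the kernel of its linearization has zero energy. It is then a constant vector in $T\Lambda_0\cap T\Lambda_3=0$. We claim that the index is zero, so that the constant solution is regular.

At $xx'$, (E2) shows that $\omega''$ is $\omega\oplus\omega'$ plus a multiple of $\langle d\Phi\wedge d\Phi'\rangle$. Scale this last term down to zero. Since $d\Phi$ vanishes on $TL_1$ and $d\Phi'$ vanishes on $TL_0'$, the pairing between $TL_0''$ and $TL_1''$ is block triangular. So the form stays nondegenerate, and the four tangent spaces stay Lagrangian.

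The linear problem now splits in two. Let $\dim N=2n$. In $TN^-\oplus TN$ the boundary conditions are
$$TL_0\oplus TL_0,\qquad \text{the diagonal},\qquad TL_1\oplus TL_1,\qquad TL_1\oplus TL_1 .$$
The total angles at the corners are $n/2$, $n/2$, $0$ and $n$. By the Riemann–Roch theorem the index is $2n$ minus their sum, which is zero. The second summand is treated in the same way.

**The chain map.** Strips which break off at the transverse end are triples of generalized strips. We apply Lemmas 3.4 and 3.6 to their three components separately. Every piece of a limit then has nonnegative dimension.

By Corollary 3.5 and Proposition 4.1, the quadrilaterals of index zero form a finite set. Those of index one degenerate only by breaking off a strip of index one in a single factor. The moduli spaces are oriented as in [WW2], since the Lagrangians are spin and the clean intersections are simply connected.

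Strips in $U^-$ are reversed strips in $U$. So the count defines a chain map
$$\Psi:CF\otimes CF'\to CF''.$$

**Triangularity.** Since $N''$ is simply connected and monotone, there is a function $\mathcal A$ on the generators of $CF''$ with the following property. A strip in $N''$ from $a$ to $b$ has index $2cE+\mathcal A(b)-\mathcal A(a)$.

Consider a quadrilateral ending at $(x,x',y'')$. Compare it with the constant one at $(x,x',xx')$, followed by a strip in $N''$ from $xx'$ to $y''$. We make this comparison in $N^-\times N'^-\times N''$, where the four Lagrangians extend to simply connected ones. If the index is zero, monotonicity gives
$$2cE=\mathcal A(xx')-\mathcal A(y'').$$
Thus $\Psi(x\otimes x')$ equals $\pm xx'$ plus terms with smaller $\mathcal A$. So $\Psi$ is an isomorphism, and it preserves the relative grading. ∎

### 7.3. Completion of the Proof

*Proof of Theorem 1.* For the standard splitting of $S^3$ of genus $k\ge g_0$, the Lagrangians are $\{A_i=1\}$ and $\{B_i=1\}$. They meet transversely in one point, so the complex is $\mathbb Z$. By Proposition 7.1, stabilizing a splitting $k\ge g_0$ times does not change its Floer homology.

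By the Reidemeister–Singer theorem, any two splittings of $Y$ have a common stabilization. We may assume that each is stabilized at least $g_0$ times. This proves invariance.

Part (2) is Proposition 7.1. Exchanging the handlebodies, while keeping the orientation of the surface, reverses the orientation of $Y$ and dualizes the complex. This gives (3).

The Euler characteristic is the intersection number of the Lagrangians in $G^{2g}$. Up to sign, it is the degree of the map $G^g\to G^g$ given by the relators of the Heegaard presentation. By [GR], this degree is the $r$-th power of the determinant of the exponent matrix. That matrix presents $H_1(Y)$, and (1) follows. ∎

**Example 7.3.** Let $G=\mathrm{SU}(n)$ with $n\ge3$, and let $Y=L(p,q)$. The Lagrangians meet cleanly along $\{A:A^p=1\}$. This is a union of flag manifolds with total Betti number $p^{n-1}$. Perturbing by perfect Morse functions gives $p^{n-1}$ generators. They all have the same parity by Theorem 1(1), so $HSI_G(Y)\cong\mathbb Z^{p^{n-1}}$.

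For $n=p=3$, the components are three central points and one full flag manifold. Multiplication by a central character preserves both Lagrangians, so it shifts all degrees by a constant. It preserves the flag manifold, so this constant is zero. The Poincaré polynomial is therefore
$$3+t^{2k}(1+2t^2+2t^4+t^6)\pmod{t^{12}-1}$$
for some $k$. No reflection of $\mathbb Z/12$ preserves it. Indeed, such a reflection would fix the degree $0$ of the unique largest coefficient, while the second summand is symmetric only about odd degrees.

By Theorem 1(3), the graded group $HSI_{\mathrm{SU}(3)}$ distinguishes $L(3,1)$ from its mirror image. In particular, it is not determined by the fundamental group.

## References

- [AH] D. Adams, L. Hedberg, *Function spaces and potential theory*, Springer, 1996.
- [AMM] A. Alekseev, A. Malkin, E. Meinrenken, *Lie group valued moment maps*, J. Differential Geom. 48 (1998).
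- [B] S. Bai, *A symplectic formula of generalized Casson invariants*, arXiv:2102.03665.
- [C] G. Cazassus, *Symplectic instanton homology: twisting, connected sums, and Dehn surgery*, arXiv:1606.00239.
- [CP] C.-H. Cho, M. Poddar, *Holomorphic orbi-discs and Lagrangian Floer cohomology of symplectic toric orbifolds*, J. Differential Geom. 98 (2014).
- [CR] W. Chen, Y. Ruan, *A new cohomology theory of orbifold*, Comm. Math. Phys. 248 (2004).
- [DF0] A. Daemi, K. Fukaya, *Atiyah–Floer conjecture: a formulation, a strategy to prove and generalizations*, arXiv:1707.03924.
- [DF1, DF2, DF3] A. Daemi, K. Fukaya, *Monotone Lagrangian Floer theory in smooth divisor complements: I, II, III*, arXiv:1808.08915, 1809.03409, 2211.02095.
- [FHS] A. Floer, H. Hofer, D. Salamon, *Transversality in elliptic Morse theory for the symplectic action*, Duke Math. J. 80 (1995).
- [GR] M. Gerstenhaber, O. Rothaus, *The solution of sets of equations in groups*, Proc. Nat. Acad. Sci. USA 48 (1962).
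- [H] J. Huebschmann, *Symplectic and Poisson structures of certain moduli spaces I*, Duke Math. J. 80 (1995).
- [J] L. Jeffrey, *Extended moduli spaces of flat connections on Riemann surfaces*, Math. Ann. 298 (1994).
- [KM] P. Kronheimer, T. Mrowka, *Knot homology groups from instantons*, J. Topol. 4 (2011).
- [LL] Y. Lekili, M. Lipyanskiy, *Geometric composition in quilted Floer theory*, Adv. Math. 236 (2013).
- [M] M. McLean, *Reeb orbits and the minimal discrepancy of an isolated singularity*, Invent. Math. 204 (2016).
- [MeW] E. Meinrenken, C. Woodward, *Canonical bundles for Hamiltonian loop group manifolds*, Pacific J. Math. 198 (2001).
- [MS] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.
- [MT] J. Martens, M. Thaddeus, *On non-abelian symplectic cutting*, Transform. Groups 17 (2012).
- [MW] C. Manolescu, C. Woodward, *Floer homology on the extended moduli space*, arXiv:0811.0805.
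- [O] Y.-G. Oh, *Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks I*, Comm. Pure Appl. Math. 46 (1993).
- [S] F. Schmäschke, *Floer homology of Lagrangians in clean intersection*, arXiv:1606.05327.
- [W] C. Woodward, *The classification of transversal multiplicity-free group actions*, Ann. Global Anal. Geom. 14 (1996).
- [WW1] K. Wehrheim, C. Woodward, *Floer field theory for coprime rank and degree*, Indiana Univ. Math. J. 69 (2020).
- [WW2] K. Wehrheim, C. Woodward, *Orientations for pseudoholomorphic quilts*, arXiv:1503.07803.
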